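\documentclass[twoside,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=3cm, bottom=3cm, left=3cm, right=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\tr}{\mathrm{Tr}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}

\theoremstyle{plain}
\newtheorem{defi}{Definition}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem*{hypo}{Assumption}
\newtheorem{prop}[theo]{Proposition}
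\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}{Remark}[section]
\numberwithin{equation}{section}

\title{\textbf{Non-tameness and undecidability of state conversion under thermal operations}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the set of states which can be reached from a given state of a finite quantum system by thermal operations. This set is known for states without coherence and for qubits, and it is an open problem to find similar necessary and sufficient conditions in general. We answer this problem negatively, in two precise senses. First, for every Hamiltonian with at least three distinct eigenvalues, every finite positive temperature and almost every initial state, the reachable set is not semialgebraic, nor definable in any o-minimal structure. Hence no family of second laws built from entropies, R\'enyi divergences and semidefinite programs of bounded size is complete, already for one qutrit. Second, there is a universal $\varepsilon_0>0$ such that no algorithm distinguishes the reachable states from those at trace distance at least $\varepsilon_0$ from all of them. Exact convertibility is undecidable even for a fixed system and a fixed initial state.
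\end{abstract}

\section{Introduction}

This paper deals with the state conversion problem for thermal operations, which are defined in Section \ref{ssec:TO}. These operations were introduced in \cite{JWZGB}. They have become the standard model for what a heat bath can do to a small quantum system when no other resource is supplied, see e.g. \cite{HO,BHORS,BHNOW} and the review \cite{Lo}.

A thermal operation couples a $d$-level system $\cS$, with Hamiltonian $H_\cS$, to a finite probe $\cE$ prepared in its Gibbs state $\rho_\cE$ at inverse temperature $\beta$. The joint evolution is a unitary $U$ commuting with $H_\cS+H_\cE$, after which the probe is discarded. The state $\rho$ of $\cS$ thus becomes
\begin{equation}\label{intro:rdm}
\cL(\rho)=\tr_{\cE}\big(U\,\rho\otimes\rho_\cE\,U^*\big).
\end{equation}
Only $\beta$ is prescribed: the size of the probe, its Hamiltonian and $U$ are arbitrary. The closure $\cC(\rho)$ of the set of all the states (\ref{intro:rdm}) is called the thermal cone of $\rho$. The problem is to find necessary and sufficient conditions, or ``second laws'', for a state $\sigma$ to belong to $\cC(\rho)$.

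When $\rho$ commutes with $H_\cS$ the answer is given by the finitely many inequalities of thermomajorization \cite{HO}. The case $d=2$ was solved in \cite{CSHO}, see also \cite{vE}. In general many necessary conditions are known, see e.g. \cite{BHNOW,LJR,CSHO}. A complete set of conditions, equivalent to a semidefinite program, was found in \cite{GJBDM} for the larger class of covariant Gibbs-preserving channels. However Ding, Ding and Hu \cite{DDH} exhibited a conversion which is allowed in that class and cannot be approximated by thermal operations. More recently, \cite{CS} obtained constraints on the joint transfer of several coherences and solved a four-level family at infinite temperature, and \cite{Al} studied the work needed to simulate covariant Gibbs-preserving channels. Simple laws reappear if one allows a correlated catalyst \cite{ST} or converts many copies of a pure state \cite{YS}. For a single copy of a coherent state with $d\geq3$ the problem has remained open, see the introductions of \cite{vE,YS}.

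We show that conditions of the expected kind do not exist. Our starting point is an idea of Bougron and Bruneau \cite[Section 3.4]{BB} on repeated interaction systems. They prove that the vanishing of entropy production forces a product state of $\cS+\cE$ to be invariant, which they call the Non-Entanglement condition, and that the logarithm of this state then provides a conserved quantity. A thermal operation is exactly an interaction which satisfies this condition for the Gibbs state of $\cS$. We apply the argument a second time, to the state $\rho$, in a form which is uniform in the size of the probe. If some populations of $\rho$ are left unchanged, a weighted entropy production vanishes, a second conserved quantity appears, and the corresponding levels decouple. This isolates slices of $\cC(\rho)$ which we can analyze exactly, and which reveal two obstructions.

The first obstruction is geometric and is present as soon as there are three energy levels. We compute a boundary curve of a slice of $\cC(\rho)$, and find that it is made of infinitely many arcs of parabolas. The junctions correspond to the integers, and record how many levels of a bosonic mode the optimal process needs in order to damp an amplitude. Consequently $\cC(\rho)$ is not definable in any o-minimal structure. This excludes every description by finitely many formulas involving polynomials, exponentials, logarithms and quantifiers over real parameters, even one designed for a single Hamiltonian, temperature and initial state. All the second laws quoted above for a single system are of this form. It also follows that the gap found in \cite{DDH} occurs for almost every initial state. This part of the paper is elementary.

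The second obstruction is algorithmic. Another slice of $\cC(\rho)$ is the set of correlation matrices of unitaries studied in \cite{DJ,HM,MR}. Combining this with the theorem $\mathrm{MIP}^*=\mathrm{RE}$ \cite{JNVWY,DFNQXY} and with a theorem of Fu, Miller and Slofstra \cite{FMS}, we prove that convertibility is undecidable. This holds with a precision which does not depend on $d$ and, for exact conversion, in a fixed dimension. General negative results on resource theories were known before. Scandi and Surace \cite{SS} prove undecidability when the generators of the free operations are part of the input, and \cite{DGKS} rules out finite complete sets of continuous faithful monotones in theories with free pure states. Neither applies to thermal operations, which form one fixed class and whose only free state is faithful.

Our results concern one copy of the system, without catalyst. They leave open whether membership in the thermal cone of a qutrit is decidable, and the geometric result does not cover degenerate Hamiltonians with only two distinct eigenvalues.

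Section \ref{sec:prelim} collects the notions and the published results that we use. In Section \ref{sec:model} we introduce thermal operations and our assumptions, and prove the decoupling property. Section \ref{sec:geom} is about the geometry of thermal cones, with Theorems \ref{theo:curve} and \ref{theo:wild} as main results. Section \ref{sec:comp} is about computability, see Theorem \ref{theo:undec}. The proofs of Theorems \ref{theo:curve} and \ref{theo:undec} occupy Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{States, traces and singular values}

All Hilbert spaces are finite dimensional, and states are identified with density matrices. We write $|X|=(X^*X)^{1/2}$, and denote by $\|X\|$, $\|X\|_1$ and $\|X\|_2$ the operator, trace and Hilbert-Schmidt norms. If $\varphi$ is a state we set $\|X\|_\varphi:=\varphi(X^*X)^{1/2}$. The relative entropy is $\Ent(\rho\,|\,\nu)=\tr\,\rho(\log\rho-\log\nu)$.

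A \emph{tracial pair} $(\cM,\varphi)$ is a finite dimensional $C^*$-algebra with a faithful tracial state. Thus $\cM$ is a direct sum of matrix algebras and $\varphi$ is a convex combination of their normalized traces. Every $X\in\cM$ can be written $X=V|X|$ with $V\in\cM$ unitary. The commutant of a Hamiltonian, with its Gibbs state at inverse temperature $\beta>0$, is a tracial pair. Conversely every tracial pair embeds in such a commutant with the same trace: take a Hamiltonian which is a suitable constant on each summand.

\begin{lemm}\label{lem:mirsky}
Let $(\cM,\varphi)$ be a tracial pair and $X,Y\in\cM$.
\begin{enumerate}
\item If $u:[0,\infty)\to\R$ is convex and non-decreasing, $V\in\cM$ is unitary and $h\geq0$, then
\[
\varphi\Big(u\big(\big||X|-h\big|\big)\Big)\leq\varphi\big(u(|X-hV|)\big).
\]
\item If $u$ is $\ell$-Lipschitz on $[0,\max(\|X\|,\|Y\|)]$, then $|\varphi(u(|X|))-\varphi(u(|Y|))|\leq\ell\,\|X-Y\|_\varphi$.
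\end{enumerate}
\end{lemm}

\begin{proof}
Let $s_k(\cdot)$ denote the singular values of a matrix, in decreasing order. By Mirsky's theorem \cite{Mi,Bh} the numbers $|s_k(X)-s_k(Y)|$ are weakly majorized by the numbers $s_k(X-Y)$. Hence
\[
\sum_ku\big(|s_k(X)-s_k(Y)|\big)\leq\sum_ku\big(s_k(X-Y)\big)
\]
for every convex non-decreasing $u$. We apply this in each summand of $\cM$. The choice $Y=hV$ gives 1. The choice $u(s)=s$, together with $\varphi(|X-Y|)\leq\|X-Y\|_\varphi$, gives 2.
\end{proof}

\subsection{Tame sets}\label{ssec:tame}

A \emph{structure} is a collection of subsets of the spaces $\R^n$, $n\geq1$, which contains all the semialgebraic sets and is stable under finite unions, complements, cartesian products and coordinate projections. Any set described from members of a structure by a first-order formula, i.e. by means of finitely many connectives and quantifiers over real variables, is again a member. A structure is \emph{o-minimal} if its members contained in $\R$ are finite unions of points and intervals. We refer to \cite{vdD} for this notion.

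\begin{defi}
A set is tame if it belongs to some o-minimal structure. A function is tame if its graph is tame.
\end{defi}

We apply this to sets of Hermitian matrices through their real coordinates. The semialgebraic sets form an o-minimal structure by the Tarski-Seidenberg theorem. So does the structure generated by the exponential function \cite{Wi}, even if one adds the restrictions of real analytic functions to compact cubes \cite{DM}.

\subsection{Correlation matrices and nonlocal games}

\begin{defi}
The Gram matrix of a family $(V_i)$ in a tracial pair $(\cM,\varphi)$ is the matrix $C_{ij}=\varphi(V_j^*V_i)$. We denote by $\cF_d$ the closure of the set of Gram matrices of $d$ unitaries, over all tracial pairs.
\end{defi}

This set was studied in \cite{DJ}. It is compact, and it is convex because one can take direct sums.

A \emph{projective measurement} in $\cM$ is a family $(P_a)_{1\leq a\leq m}$ of orthogonal projections with sum $\un$. For a finite set $\cX$, let $\cQ(\cX,m)$ be the closure of the set of arrays
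\begin{equation}\label{def:corr}
p(a,b|x,y)=\varphi(P_{xa}P_{yb}),\qquad x,y\in\cX,\quad 1\leq a,b\leq m,
\end{equation}
where $(\cM,\varphi)$ is a tracial pair and each $(P_{xa})_a$ is a projective measurement in $\cM$. A \emph{game} consists of a rational probability distribution $\pi$ on $\cX\times\cX$ and of numbers $D(a,b|x,y)\in\{0,1\}$. Its synchronous value is
\[
\omega:=\max_{p\in\cQ(\cX,m)}\ \sum_{x,y}\pi(x,y)\sum_{a,b}D(a,b|x,y)\,p(a,b|x,y).
\]
The next two theorems are used only for the results of Section \ref{sec:comp}. The first one is the version of $\mathrm{MIP}^*=\mathrm{RE}$ \cite{JNVWY} with answers of constant length, due to Dong et al. \cite{DFNQXY}. See also \cite{CM} for its formulation with synchronous strategies.

\begin{theo}\label{theo:mip}
There exist $m\in\N$, a rational $s<1$, and an algorithm which associates to each Turing machine $M$ a game with $m$ answers such that $\omega=1$ if $M$ halts and $\omega\leq s$ otherwise.
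\end{theo}

An array $p$ is a \emph{synchronous correlation} if each $p(\cdot,\cdot|x,y)$ is a probability distribution and $p(a,b|x,x)=0$ for $a\neq b$. By \cite{KPS}, $\cQ(\cX,m)$ is the set of synchronous correlations which are limits of finite dimensional quantum correlations. The main theorem of \cite{FMS}, which holds for synchronous correlations as stated in that paper, therefore reads as follows.

\begin{theo}\label{theo:fms}
There exist $\cX$ and $m$ such that no algorithm decides whether a synchronous correlation with real algebraic entries belongs to $\cQ(\cX,m)$.
\end{theo}

\section{Thermal operations}\label{sec:model}

\subsection{Thermal operations and thermal cones}\label{ssec:TO}

We fix $0<\beta<\infty$. The system $\cS$ has Hilbert space $\C^d$, Hamiltonian $H_\cS$ and Gibbs state $\gamma=\e^{-\beta H_\cS}/\tr\,\e^{-\beta H_\cS}$. A \emph{probe} is a finite dimensional system $\cE$ with an arbitrary Hamiltonian $H_\cE$, in its Gibbs state $\rho_\cE$ at the same inverse temperature.

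\begin{defi}
A thermal operation is a map of the form (\ref{intro:rdm}), where $\cE$ is a probe and $U$ is a unitary commuting with $H_\cS+H_\cE$. The thermal cone $\cC(\rho)$ of a state $\rho$ is the closure of the set of its images by all thermal operations.
\end{defi}

Given $\rho$, we always work in an orthonormal eigenbasis $e_0,\ldots,e_{d-1}$ of $H_\cS$ such that $\rho_{ij}=0$ whenever $i\neq j$ and $E_i=E_j$, where $E_i$ is the energy of $e_i$. One obtains it by diagonalizing the compression of $\rho$ to each eigenspace. We write $P_i=|e_i\rangle\langle e_i|$, $\gamma=\sum_i\gamma_iP_i$, and
\[
p_i:=\rho_{ii},\qquad y_i:=p_i/\gamma_i .
\]

\noindent{\bf Notation.} Given a thermal operation we write $U=\sum_{i,j}|e_i\rangle\langle e_j|\otimes U_{ij}$ and $A_i:=U_{ii}$. We set $\varphi(X):=\tr(\rho_\cE X)$ and $\Omega(X):=\tr(\gamma\otimes\rho_\cE\,X)$, and $\cM$ denotes the commutant of $H_\cE$. Identity factors in tensor products are omitted.

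\medskip

Conservation of energy means that $[H_\cE,U_{ij}]=(E_j-E_i)U_{ij}$. In particular the $A_i$ are contractions in the tracial pair $(\cM,\varphi)$, and
\begin{equation}\label{eq:kms}
\gamma_j\,U_{ij}\,\rho_\cE=\gamma_i\,\rho_\cE\,U_{ij}.
\end{equation}
Since $\varphi$ vanishes on commutators with $H_\cE$, we also get
\begin{equation}\label{eq:modes}
\cL(\rho)_{ij}=\sum_{k,l\,:\,E_k-E_l=E_i-E_j}\rho_{kl}\ \varphi(U_{jl}^*U_{ik}).
\end{equation}
The \emph{flow} from level $j$ to level $i$ is $J_{ij}:=\gamma_j\varphi(U_{ij}^*U_{ij})=\|P_iUP_j\|_\Omega^2$. The operators $U$ and $P_i$ belong to the commutant of $H_\cS+H_\cE$, on which $\Omega$ is a trace. Together with (\ref{eq:modes}) and our choice of basis, this gives
\begin{equation}\label{eq:flows}
\sum_iJ_{ij}=\gamma_j,\qquad\sum_jJ_{ij}=\gamma_i,\qquad\cL(\rho)_{ii}=\sum_jJ_{ij}\,y_j .
\end{equation}

\subsection{Assumptions}

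The results of Section \ref{sec:geom} hold under one assumption on the Hamiltonian and one on the initial state.

\begin{hypo}[{\bf 3L}]
$H_\cS$ has at least three distinct eigenvalues.
\end{hypo}

\begin{hypo}[{\bf GEN}]
The numbers $y_0,\ldots,y_{d-1}$ are pairwise distinct, and $\rho_{ij}\neq0$ whenever $E_i\neq E_j$.
\end{hypo}

\begin{rema}\label{rem:generic}
Assumption ({\bf GEN}) holds for Lebesgue almost every state. Indeed its first part is the non-vanishing of a discriminant depending on the diagonal blocks of $\rho$. Once these blocks are fixed, the second part excludes finitely many hyperplanes. If $H_\cS$ is non-degenerate, ({\bf GEN}) also holds for the uniform superposition
\begin{equation}\label{def:rhod}
\rho^{(d)}:=\frac1d\sum_{i,j}|e_i\rangle\langle e_j| .
\end{equation}
\end{rema}

The following non-resonance assumption will be needed for one statement of Section \ref{sec:comp}. It holds for instance if $E_i=2^i$.

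\begin{hypo}[{\bf NR}]
The differences $E_i-E_j$, $i\neq j$, are pairwise distinct and non-zero.
\end{hypo}

\subsection{The Non-Entanglement condition and the decoupling of levels}

A unitary $U$ commutes with $H_\cS+H_\cE$ if and only if it leaves $\gamma\otimes\rho_\cE$ invariant. This is the Non-Entanglement condition of \cite{BB} for the triple $(U,\gamma,\rho_\cE)$; see also \cite{LSBNW} for a characterization of thermal operations along these lines. Suppose that a second faithful diagonal state $\rho$ is invariant under $\cL$ and produces no entropy. By the argument of \cite{BB}, $U$ then commutes with $\rho\otimes\rho_\cE$ too, and therefore with $\log\rho-\log\gamma$. We need a version of this statement which applies to a part of the levels and survives the limit of large probes. It rests on the following balance equation.

\begin{lemm}\label{lem:balance}
Let $k$ be a non-decreasing Lipschitz function on $[0,\infty)$. For every thermal operation,
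\begin{equation}\label{eq:balance}
\sum_ik(y_i)\big(p_i-\cL(\rho)_{ii}\big)=\sum_{i,j}c_{ij}J_{ij},\qquad c_{ij}:=\int_{y_j}^{y_i}(t-y_j)\,k'(t)\,{\rm d}t\ \geq0 .
\end{equation}
\end{lemm}

\begin{proof}
By (\ref{eq:flows}) the left-hand side equals $\sum_{i,j}J_{ij}\,y_j\,(k(y_j)-k(y_i))$. With $\Psi(y)=\int_0^ytk'(t)\,{\rm d}t$, the first two identities in (\ref{eq:flows}) give $\sum_{i,j}J_{ij}(\Psi(y_i)-\Psi(y_j))=0$. Adding the two sums gives (\ref{eq:balance}).
\end{proof}

\begin{rema}
If $\rho$ is faithful and diagonal and $k(y_i)=\log y_i$, then (\ref{eq:balance}) equals $\Ent(U\rho\otimes\rho_\cE U^*\,|\,\rho\otimes\rho_\cE)$. For an invariant $\rho$ this is the entropy production of \cite{BB}. Other choices of $k$ give weighted entropy productions, which can ignore the flows inside a group of levels.
\end{rema}

\begin{prop}[Decoupling]\label{prop:decoupling}
Suppose that the $y_i$ are pairwise distinct. Let $I$ be a possibly empty set of levels such that the convex hull $Y$ of $\{y_i\,|\,i\in I\}$ contains no $y_j$ with $j\notin I$. If $\sigma\in\cC(\rho)$ satisfies $\sigma_{jj}=p_j$ for all $j\notin I$, then $\sigma$ is a limit of images of $\rho$ by thermal operations whose unitaries commute with every $P_j$, $j\notin I$.
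\end{prop}

\begin{proof}
We call a pair $(i,j)$ crossing if $i\neq j$ and $i,j$ are not both in $I$. Let $k$ be a primitive of the indicator function of the complement of $Y$. Then $c_{ij}>0$ for every crossing pair. Moreover $k(y_i)$ is constant on $I$ and $\sum_{i\in I}(p_i-\sigma_{ii})=0$, so that $\sum_ik(y_i)(p_i-\sigma_{ii})=0$. Consider a sequence of thermal operations along which $\cL(\rho)\to\sigma$. By Lemma \ref{lem:balance}, along this sequence
\[
\eta^2:=\sum_{(i,j)\ {\rm crossing}}J_{ij}\ \longrightarrow\ 0 .
\]

We now correct each unitary $U$. Let $P_I=\sum_{i\in I}P_i$ and $W=P_IUP_I+\sum_{j\notin I}P_jUP_j$. The blocks $P_iUP_j$ are mutually orthogonal for the scalar product $\Omega(X^*X')$, hence $\|U-W\|_\Omega=\eta$ and $\|W\|^2_\Omega=1-\eta^2$. The operator $W$ is a contraction in the $C^*$-algebra of operators commuting with $H_\cS+H_\cE$ and with the $P_j$, $j\notin I$. Write $W=V|W|$ with $V$ a unitary of this algebra. Then
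\[
\|V-W\|^2_\Omega=\Omega\big((\un-|W|)^2\big)\leq\Omega\big(\un-|W|^2\big)=\eta^2,
\]
so $\|U-V\|_\Omega\leq2\eta$. Since $\rho\leq\gamma/\gamma_{\min}$, where $\gamma_{\min}=\min_i\gamma_i$, we obtain
\[
\big\|U\rho\otimes\rho_\cE U^*-V\rho\otimes\rho_\cE V^*\big\|_1\leq2\,\big\|(U-V)(\rho\otimes\rho_\cE)^{1/2}\big\|_2\leq4\,\eta\,\gamma_{\min}^{-1/2}.
\]
This bound does not depend on the probe, so we may replace $U$ by $V$ along the sequence.
\end{proof}

\subsection{A toy example}\label{ssec:toy}

We recall how a single bosonic mode acts on two levels, see e.g. \cite{CSHO,HD}. Suppose that $E_0<E_1$ and let $q=\e^{-\beta(E_1-E_0)}$. The probe has an orthonormal basis $|0\rangle,\ldots,|L\rangle$ with $H_\cE|t\rangle=t(E_1-E_0)|t\rangle$, so that the Gibbs weight of $|t\rangle$ is proportional to $q^t$.

Let $(x_t)_{t\geq0}$ and $(x'_t)_{t\geq0}$ be complex numbers with $|x_0|=1$ and $|x'_t|=|x_{t+1}|\leq1$. For $0\leq t<L$ the vectors $e_0\otimes|t+1\rangle$ and $e_1\otimes|t\rangle$ have the same energy. On their span we let $U$ be a $2\times2$ unitary matrix with diagonal entries $x_{t+1}$ and $x'_t$, which exists because these numbers have the same modulus. We let $U$ multiply $e_0\otimes|0\rangle$ by $x_0$, and fix $e_1\otimes|L\rangle$ and all the $e_j\otimes|t\rangle$ with $j\geq2$. This defines a thermal operation with
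\begin{equation}\label{eq:toy}
A_0={\rm diag}(x_0,\ldots,x_L),\qquad A_1={\rm diag}(x'_0,\ldots,x'_{L-1},1),\qquad A_j=\un\quad(j\geq2).
\end{equation}

Suppose now that we require $x'_t=x_t-h$ for some $h>0$. Then $|x_{t+1}|=|x_t-h|$, so the modulus of $x_t$ decreases by at most $h$ at each step, and it takes about $1/h$ steps to make it small. The number of steps is an integer, and it jumps infinitely often as $h\to0$. The next section shows that these jumps are visible in $\cC(\rho)$, and that no other probe can smooth them out.

\section{Geometry of thermal cones}\label{sec:geom}

Throughout this section we suppose that ({\bf 3L}) and ({\bf GEN}) hold.

\subsection{An exactly solvable family of slices}

Order the levels according to the value of $y_i$. Two consecutive levels must have different energies. We label them $0$ and $1$, with $E_0<E_1$, and we give the label $2$ to a level whose energy differs from $E_0$ and $E_1$. Proposition \ref{prop:decoupling} applies to $I=\{0,1\}$, and $\rho_{01},\rho_{02},\rho_{12}$ are non-zero. Let
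\[
q:=\frac{\gamma_1}{\gamma_0}\in(0,1),\qquad\kappa:=\frac{q}{1+q}\in\Big(0,\frac12\Big).
\]

To a state $\sigma$ we associate the number $g(\sigma)$ defined by $\sigma_{00}=\gamma_0\big(g(\sigma)y_0+(1-g(\sigma))y_1\big)$, and the Hermitian matrix $G(\sigma)=(G_{ij})_{0\leq i,j\leq2}$ with entries
\[
G_{00}=g(\sigma),\qquad G_{11}=1-\frac{1-g(\sigma)}{q},\qquad G_{22}=1,\qquad G_{ij}=\frac{\sigma_{ij}}{\rho_{ij}}\quad(i\neq j).
\]
For $0<h\leq1$ we put $(w_0,w_1,w_2)=(1,-1,-h)$ and $\Delta_h(\sigma):=\sum_{i,j}w_iw_jG_{ij}$. Both $g$ and $\Delta_h$ are real affine functions of $\sigma$. Their meaning is given by the following lemma.

\begin{lemm}\label{lem:gram}
Let $\sigma=\cL(\rho)$, where the unitary $U$ commutes with $P_j$ for all $j\geq2$. Then $A_2$ is unitary and $G(\sigma)$ is the Gram matrix of $A_0,A_1,A_2$. In particular
\[
g(\sigma)=\|A_0\|_\varphi^2,\qquad\Delta_h(\sigma)=\|A_0-A_1-hA_2\|^2_\varphi .
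\]
\end{lemm}

\begin{proof}
The only off-diagonal blocks of $U$ which can be non-zero are $U_{01}$ and $U_{10}$, so $A_2$ is unitary. Since $E_0\neq E_1$, for distinct $i,j\in\{0,1,2\}$ only the term $(k,l)=(i,j)$ survives in (\ref{eq:modes}). Thus $\sigma_{ij}=\rho_{ij}\varphi(A_j^*A_i)$. By (\ref{eq:flows}) we have $J_{01}=\gamma_0-J_{00}$ and $\sigma_{00}=J_{00}y_0+J_{01}y_1$, hence $g(\sigma)=J_{00}/\gamma_0=\varphi(A_0^*A_0)$. Finally $\varphi(A_1^*A_1)=(\gamma_1-J_{01})/\gamma_1=G_{11}$.
\end{proof}

We consider the slices
\[
\cC_h:=\big\{\sigma\in\cC(\rho)\ \big|\ \sigma_{jj}=p_j\ \mbox{ for all } j\geq2,\quad\Delta_h(\sigma)=0\big\},\qquad 0<h\leq1,
\]
and ask how much population can be exchanged between the levels $0$ and $1$ within $\cC_h$. The answer involves the following function.

\begin{defi}\label{def:f}
Let $f$ be the $C^1$ and piecewise quadratic function on $[0,\infty)$ such that $f(0)=\kappa/(1-q^2)$, $f'(0)=0$, and
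\[
f''(r)=\begin{cases}\dfrac{2(1-q^n)}{1-q}&\mbox{if }|r-n|<\kappa\mbox{ for some }n\in\{0,1,2,\ldots\},\\[3mm]
\dfrac{2}{1-q}&\mbox{if }|r-n|>\kappa\mbox{ for all }n\in\{0,1,2,\ldots\}.\end{cases}
\]
\end{defi}

\begin{theo}\label{theo:curve}
Suppose ({\bf 3L}) and ({\bf GEN}) hold. For every $0<h\leq1$ the set $\cC_h$ is not empty, and
\begin{equation}\label{eq:curve}
\Gamma(h):=\min_{\sigma\in\cC_h}g(\sigma)=(1-q)\,h^2f(1/h).
\end{equation}
\end{theo}

\begin{rema}
The graph of $\Gamma$ consists of infinitely many arcs of parabolas, which meet at the points $h=1/(n\pm\kappa)$ in $(0,1)$. The minimum is approached with the single mode of Section \ref{ssec:toy}. The main point is the lower bound, which covers all probes and hence operators $A_i$ which are neither normal nor commuting.
\end{rema}

\subsection{Absence of tame second laws}

\begin{theo}\label{theo:wild}
Suppose ({\bf 3L}) and ({\bf GEN}) hold. Then every structure which contains $\cC(\rho)$ contains the set of positive integers. In particular $\cC(\rho)$ is not tame, and it is not semialgebraic.
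\end{theo}

\begin{proof}
Consider a structure containing $\cC(\rho)$. The function $(h,\sigma)\mapsto\Delta_h(\sigma)$ is polynomial and $g$ is affine, so the graph of $\Gamma$ is described from $\cC(\rho)$ by a first-order formula. By (\ref{eq:curve}) the structure contains the graph of $f$ on $(1,\infty)$. It then contains the graphs of $f'$ and of its right and left derivatives $f''_+$ and $f''_-$. By Definition \ref{def:f},
\[
\{r-\kappa\ |\ r>1,\ f''_+(r)>f''_-(r)\}=\{1,2,3,\ldots\}.\qedhere
\]
\end{proof}

A family of second laws is usually given by functions $\sigma\mapsto S(\theta,\sigma)$ which depend on a parameter $\theta$ and cannot increase under thermal operations. Infinite values can be removed by composing with $t\mapsto t/(1+|t|)$.

\begin{coro}\label{coro:laws}
Suppose ({\bf 3L}) and ({\bf GEN}) hold. Let $\Theta\subset\R^n$, and let $S(\theta,\sigma)$ be a tame function of $\theta\in\Theta$ and of the state $\sigma$. Then
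\[
\cC(\rho)\neq\{\sigma\ |\ S(\theta,\sigma)\leq S(\theta,\rho)\ \mbox{ for all }\theta\in\Theta\}.
\]
\end{coro}

\begin{proof}
The right-hand side is described from the graph of $S$ by a first-order formula, hence it is tame.
\end{proof}

\begin{rema}\label{rem:laws}
The function $S$ may depend in any way on $H_\cS$, $\beta$ and $\rho$. One can quantify over the spectral decompositions of a matrix of fixed size, so powers and logarithms of such matrices belong to the structure generated by the exponential. The corollary therefore applies to the free energies of all orders of \cite{BHNOW}, to the free coherences of \cite{LJR}, to all $\alpha$-$z$ R\'enyi divergences, to the conditions of \cite{GJBDM}, and to all of these taken together. It also applies to the values of semidefinite programs of bounded size whose data are polynomial in $(\theta,\sigma)$.
\end{rema}

Let $\cC_{\rm cov}(\rho)$ be the set of images of $\rho$ by the quantum channels which fix $\gamma$ and commute with the free evolution of $\cS$. It contains $\cC(\rho)$. It is semialgebraic, because these channels are defined by linear equations and the positivity of their Choi matrix. For a non-degenerate qubit one has $\cC(\rho)=\cC_{\rm cov}(\rho)$ \cite{CSHO,vE}. With Remark \ref{rem:generic} we get the following statement, whose first part extends the example of \cite{DDH}.

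\begin{coro}
1) If ({\bf 3L}) holds then $\cC(\rho)\neq\cC_{\rm cov}(\rho)$ for almost every $\rho$, at every finite positive temperature.

\noindent 2) If $H_\cS$ is non-degenerate, all its thermal cones are tame if and only if $d\leq2$.
\end{coro}

\section{Computability of thermal cones}\label{sec:comp}

The jumps of $f''$ decay like $q^n$, so Theorem \ref{theo:wild} is a statement about exact descriptions. We now show that approximate descriptions are obstructed too. In this section $H_\cS$ is non-degenerate and the initial state is the uniform superposition $\rho^{(d)}$ defined in (\ref{def:rhod}).

\subsection{Thermal cones and correlation matrices}

\begin{prop}\label{prop:slice}
1) A state $\sigma$ whose diagonal entries all equal $1/d$ belongs to $\cC(\rho^{(d)})$ if and only if $d\sigma\in\cF_d$.

\noindent 2) Suppose ({\bf NR}) holds. For every $\sigma\in\cC(\rho^{(d)})$, the matrix with unit diagonal and off-diagonal entries $d\sigma_{ij}$ belongs to $\cF_d$.
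\end{prop}

\begin{proof}
1) The unitaries which commute with $H_\cS+H_\cE$ and with all the $P_i$ are those of the form $\sum_iP_i\otimes V_i$, with $V_i\in\cM$ unitary. They send $\rho^{(d)}$ to $C/d$, where $C$ is the Gram matrix of the $V_i$. Every tracial pair can be realized in a probe, which proves the ``if'' part. The numbers $y_i=1/(d\gamma_i)$ are pairwise distinct, so the converse is Proposition \ref{prop:decoupling} with $I=\emptyset$.

2) Since $\cF_d$ is closed we may assume that $\sigma=\cL(\rho^{(d)})$. By ({\bf NR}) and (\ref{eq:modes}) we have $d\sigma_{ij}=\varphi(A_j^*A_i)$ for $i\neq j$. Write $A_i=V_i|A_i|$ with $V_i\in\cM$ unitary. Then $A_i$ is the mean of the two unitaries $V_i^\pm=V_i\big(|A_i|\pm\ii(\un-|A_i|^2)^{1/2}\big)$. Our matrix is the average of the Gram matrices of the families $(V_i^{\epsilon_i})_i$ over independent uniform signs $\epsilon_i$, and $\cF_d$ is convex.
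\end{proof}

\begin{rema}
The link between $\cF_d$ and the Schur multipliers which admit a tracial dilation is due to Haagerup and Musat \cite{HM}. What Proposition \ref{prop:slice} adds is that exchanging energy with the probe does not help, and that $\cF_d$ can be read off from the images of a single state.
\end{rema}

\subsection{Undecidability}

We fix, for each $d$, a non-degenerate Hamiltonian on $\C^d$. An \emph{instance} is a pair $(d,\sigma)$, where $\sigma$ is a state whose entries in the basis $(e_i)$ belong to $\Q+\ii\Q$. We call it \emph{reachable} if $\sigma\in\cC(\rho^{(d)})$, and \emph{$\varepsilon$-far} if $\|\sigma-\sigma'\|_1\geq\varepsilon$ for all $\sigma'\in\cC(\rho^{(d)})$.

\begin{theo}\label{theo:undec}
There exist universal constants $\varepsilon_0>0$ and $d_0\in\N$ such that the following holds, for every $\beta\in(0,\infty)$ and every choice of the non-degenerate Hamiltonians.

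\noindent 1) The set of instances which are not reachable is not recursively enumerable.

\noindent 2) If all the Hamiltonians satisfy ({\bf NR}), no recursively enumerable set contains every $\varepsilon_0$-far instance and no reachable instance. In particular no algorithm distinguishes reachable instances from $\varepsilon_0$-far ones.

\noindent 3) For each fixed $d\geq d_0$, no algorithm decides whether a state with algebraic entries belongs to $\cC(\rho^{(d)})$.
\end{theo}

\begin{rema}
Parts 1) and 3) apply to a truncated harmonic oscillator. The undecidability does not come from the data $\beta$ and $H_\cS$, which the reductions never use. In 2) the dimension has to vary, because a fixed compact set is approximated to any given precision by a finite list of rational points.
\end{rema}

A sequence of real functions $S_n(d,\sigma)$ is called computable if an algorithm approximates $S_n(d,\sigma)$ to any requested precision, given $n$ and an instance. Such a sequence may use arbitrarily large reference systems or semidefinite programs, so it need not be tame.

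\begin{coro}
Suppose that all the Hamiltonians satisfy ({\bf NR}). Let $(S_n)_n$ be a computable sequence such that the inequalities $S_n(d,\sigma)\leq S_n(d,\rho^{(d)})$, $n\in\N$, hold for every reachable instance. Then they all hold for some $\varepsilon_0$-far instance.
\end{coro}

\begin{proof}
The instances which violate one of these inequalities form a recursively enumerable set containing no reachable instance. Apply Theorem \ref{theo:undec} 2).
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{theo:curve}}

The proof relies on two lemmas. The first one says that $f$ solves the dynamic programming equation suggested by the toy example.

\begin{lemm}\label{lem:bellman}
For $h>0$ let $f_h(r):=h^2f(r/h)$. The function $f_h$ is convex, non-decreasing, constant on $[0,\kappa h]$, and satisfies
\begin{equation}\label{eq:bellman}
f_h(r)\leq r^2+q\,f_h(|r-h|)\qquad\mbox{for all }r\geq0,
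\end{equation}
with equality when $r\geq\kappa h$.
\end{lemm}

\begin{proof}
By scaling we may take $h=1$. The first three properties follow from $f'(0)=0$, $f''\geq0$, and $f''=0$ on $(0,\kappa)$. Let $R(r)=r^2+qf(|r-1|)-f(r)$. This function is $C^1$ because $f'(0)=0$.

For $\kappa\leq r\leq1-\kappa$ we have
\[
f(r)=\frac{\kappa}{1-q^2}+\frac{(r-\kappa)^2}{1-q}=\frac{r^2+q(1-r)^2}{1-q^2}.
\]
The same formula applies to $1-r$, and gives $R=0$ on $[\kappa,1-\kappa]$.

For $r>1-\kappa$, away from the points $n\pm\kappa$, we have $R''(r)=2+qf''(|r-1|)-f''(r)$. This vanishes, because
\[
2+q\,\frac{2(1-q^{n-1})}{1-q}=\frac{2(1-q^n)}{1-q}\quad(n\geq1)\qquad\mbox{and}\qquad2+q\,\frac{2}{1-q}=\frac{2}{1-q}.
\]
Hence $R=0$ on $[\kappa,\infty)$. Finally, on $(0,\kappa)$ we have $R''=2+2q>0$, and $R(\kappa)=R'(\kappa)=0$. Thus $R\geq0$ on $[0,\kappa]$.
\end{proof}

The second lemma shows that, for any probe, the singular values of $A_0$ and $A_1$ are related as in the toy example. It is a weighted form of the cosine-sine decomposition of a unitary matrix.

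\begin{lemm}\label{lem:shift}
Suppose that the unitary $U$ of a thermal operation commutes with $P_j$ for all $j\geq2$. Then, for every function $u:[0,1]\to\R$,
\begin{equation}\label{eq:shift}
\varphi\big(u(|A_0|)\big)-q\,\varphi\big(u(|A_1|)\big)=(1-q)\,u(1).
\end{equation}
\end{lemm}

\begin{proof}
Let $B=U_{10}$. Since $U$ is unitary, $A_0^*A_0=\un-B^*B$ and $A_1A_1^*=\un-BB^*$. By (\ref{eq:kms}) we have $B\rho_\cE=q\rho_\cE B$. Hence, for $n\geq1$,
\[
\varphi\big((B^*B)^n\big)=\tr\big(B\rho_\cE B^*(BB^*)^{n-1}\big)=q\,\varphi\big((BB^*)^n\big).
\]
By polynomial interpolation on the spectra, $\varphi(v(B^*B))=q\,\varphi(v(BB^*))$ for every function $v$ with $v(0)=0$. The choice $v(s)=u(\sqrt{1-s})-u(1)$ gives (\ref{eq:shift}) with $|A_1^*|$ in place of $|A_1|$. These two operators are conjugate by a unitary of $\cM$, on which $\varphi$ is a trace.
\end{proof}

\noindent{\bf Lower bound.} Let $\sigma=\cL(\rho)$, where $U$ commutes with $P_j$ for all $j\geq2$. Let $\ell$ be a Lipschitz constant for $f_h$ on $[0,2]$, an interval which contains the singular values of $A_1$ and of $A_0-hA_2$. Then
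\begin{eqnarray*}
\varphi\big(f_h(|A_0|)\big)&\leq&g(\sigma)+q\,\varphi\Big(f_h\big(\big||A_0|-h\big|\big)\Big)\\
&\leq&g(\sigma)+q\,\varphi\big(f_h(|A_0-hA_2|)\big)\\
&\leq&g(\sigma)+q\,\varphi\big(f_h(|A_1|)\big)+\ell\,\Delta_h(\sigma)^{1/2}.
\end{eqnarray*}
Line 1 is (\ref{eq:bellman}) applied to $|A_0|$, together with Lemma \ref{lem:gram}. Line 2 is the first part of Lemma \ref{lem:mirsky}, which applies because $A_2$ is unitary. Line 3 is its second part, together with Lemma \ref{lem:gram} again. Using Lemma \ref{lem:shift} with $u=f_h$ we conclude that
\[
(1-q)f_h(1)\leq g(\sigma)+\ell\,\Delta_h(\sigma)^{1/2}.
\]
The constant $\ell$ does not depend on the probe. By Proposition \ref{prop:decoupling} every element of $\cC_h$ is a limit of such states $\sigma$. Therefore $g\geq(1-q)f_h(1)$ on $\cC_h$.

\medskip

\noindent{\bf Upper bound.} Define $r_0=1$ and $r_{t+1}=\max(|r_t-h|,\kappa h)$. Since $h\leq1$, we have $\kappa h\leq r_t\leq1$ for all $t$. The equality case of Lemma \ref{lem:bellman}, and the fact that $f_h$ is constant on $[0,\kappa h]$, give $f_h(r_t)=r_t^2+qf_h(r_{t+1})$. Iterating, we get
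\[
f_h(1)=\sum_{t\geq0}q^tr_t^2 .
\]
Since $|r_t-h|\leq r_{t+1}\leq r_t+h$, there exists $x_t\in\C$ with $|x_t|=r_t$ and $|x_t-h|=r_{t+1}$. Let $\sigma_L$ be the image of $\rho$ by the thermal operation of Section \ref{ssec:toy} with these $x_t$ and with $x'_t=x_t-h$. Then $(\sigma_L)_{jj}=p_j$ for $j\geq2$. By (\ref{eq:toy}), the operator $A_0-A_1-hA_2$ has norm at most $3$ and is supported on $|L\rangle$, whose Gibbs weight is at most $q^L$. Lemma \ref{lem:gram} gives
\[
0\leq\Delta_h(\sigma_L)\leq9q^L,\qquad g(\sigma_L)=\frac{1-q}{1-q^{L+1}}\sum_{t=0}^Lq^tr_t^2 .
\]
Any limit point $\sigma$ of $(\sigma_L)_L$ therefore belongs to $\cC_h$ and satisfies $g(\sigma)=(1-q)f_h(1)$. This proves (\ref{eq:curve}). \qed

\subsection{Proof of Theorem \ref{theo:undec}}

We encode a projection $P$ by the two unitaries $\un-2P$ and $\un+(\ii-1)P$. A device of this kind is used in \cite{MR} to pass from projections to unitary correlation matrices. We need a stable version of it, whose second half is a standard rounding argument, compare \cite{KPS,FMS}.

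\begin{lemm}\label{lem:round}
For each $m$ there is a constant $K$ with the following property. Let $R_a,T_a$, $1\leq a\leq m$, be unitaries in a tracial pair $(\cM,\varphi)$, let $Z_a=(\un-R_a)/2$, and let
\[
\eta^2=\sum_a\big\|T_a-\un-(\ii-1)Z_a\big\|_\varphi^2+\Big\|\sum_aZ_a-\un\Big\|_\varphi^2 .
\]
Then there is a projective measurement $(P_a)_a$ in $\cM$ with $\|Z_a-P_a\|_\varphi\leq K\eta^{1/2}$ for all $a$.
\end{lemm}

\begin{proof}
Since $\|Z_a\|\leq1$ we may assume $\eta\leq1$. The implicit constants below depend only on $m$. Let $T'_a=\un+(\ii-1)Z_a$. As $R_a$ is unitary we have $2Z_a^*Z_a=Z_a+Z_a^*$, hence $(T'_a)^*T'_a=\un+{\rm Im}\,R_a$. Comparing with $T_a^*T_a=\un$ gives $\|{\rm Im}\,R_a\|_\varphi=O(\eta)$.

Let $\Pi_a$ be the spectral projection of $R_a$ on $\{{\rm Re}\,z<0\}$. A point $z$ of the unit circle is at distance at most $\sqrt2\,|{\rm Im}\,z|$ from the nearest of $\pm1$, so $\|Z_a-\Pi_a\|_\varphi=O(\eta)$. Thus $\Sigma=\sum_a\Pi_a$ satisfies $\|\Sigma-\un\|_\varphi=O(\eta)$, and
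\[
\sum_{a\neq b}\|\Pi_a\Pi_b\|_\varphi^2=\varphi(\Sigma^2-\Sigma)=O(\eta).
\]
Let $Y=\sum_aa\,\Pi_a$. Then $\|(Y-a)\Pi_a\|_\varphi=O(\eta^{1/2})$. Partition $\R$ into $m$ intervals according to the nearest point of $\{1,\ldots,m\}$, and let $(P_a)_a$ be the corresponding spectral projections of $Y$. Since $\un-P_a\leq4(Y-a)^2$, we get $\|(\un-P_a)\Pi_a\|_\varphi=O(\eta^{1/2})$. Hence also $\|P_a\Pi_b\|_\varphi=O(\eta^{1/2})$ for $b\neq a$. The lemma follows from the identity
\[
P_a-\Pi_a=P_a(\un-\Sigma)+\sum_{b\neq a}P_a\Pi_b-(\un-P_a)\Pi_a .\qedhere
\]
\end{proof}

Given $\cX$ and $m$, let $\cJ=\{*\}\cup\big(\cX\times\{1,\ldots,m\}\times\{1,2\}\big)$. For a family of unitaries $V=(V_c)_{c\in\cJ}$ in a tracial pair we write $R_{xa}=V_{(x,a,1)}$ and $T_{xa}=V_{(x,a,2)}$, and we set
\[
Z_{xa}=\frac{V_*-R_{xa}}2,\qquad\eta_x^2=\sum_a\big\|T_{xa}-V_*-(\ii-1)Z_{xa}\big\|_\varphi^2+\Big\|\sum_aZ_{xa}-V_*\Big\|_\varphi^2 .
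\]
The quantities $\eta_x^2$ and $\varphi(Z_{yb}^*Z_{xa})$ are linear functions of the Gram matrix of $V$. This matrix does not change if we multiply all the $V_c$ on the left by $V_*^*$, so we may assume $V_*=\un$. Lemma \ref{lem:round}, applied for each $x$, then gives an array $p$ of the form (\ref{def:corr}) such that
\begin{equation}\label{eq:round}
\big|\varphi(Z_{yb}^*Z_{xa})-p(a,b|x,y)\big|\leq K\big(\eta_x^{1/2}+\eta_y^{1/2}\big).
\end{equation}
Conversely, projective measurements $(P_{xa})$ define the family of unitaries
\begin{equation}\label{eq:honest}
V_*=\un,\qquad R_{xa}=\un-2P_{xa},\qquad T_{xa}=\un+(\ii-1)P_{xa},
\end{equation}
for which $Z_{xa}=P_{xa}$ and $\eta_x=0$.

\medskip

\noindent{\bf Proof of 1) and 2).} Let $m$ and $s$ be as in Theorem \ref{theo:mip}, and let $\delta=(1-s)/2$. Fix an integer $\lambda\geq1$ such that $2m^2Kt^{1/2}-\lambda t^2\leq\delta$ for all $t\geq0$. Given a Turing machine $M$, consider the associated game. Let $\bar\pi$ be the mean of the two marginals of $\pi$, and discard the questions with $\bar\pi(x)=0$.

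\smallskip

\noindent\emph{Step 1: a quadratic form in unitaries.} Define
\[
\Phi(V)=\sum_{x,y}\pi(x,y)\sum_{a,b}D(a,b|x,y)\,{\rm Re}\,\varphi(Z_{yb}^*Z_{xa})-\lambda\sum_x\bar\pi(x)\,\eta_x^2 .
\]
By (\ref{eq:honest}), $\sup_V\Phi(V)\geq\omega$. By (\ref{eq:round}) and the choice of $\lambda$,
\[
\Phi(V)\leq\omega+\sum_x\bar\pi(x)\big(2m^2K\eta_x^{1/2}-\lambda\eta_x^2\big)\leq\omega+\delta .
\]
Hence $\sup\Phi\geq1$ if $M$ halts, and $\sup\Phi\leq1-\delta$ otherwise. Expanding the definition of $\Phi$ we can write
\[
\Phi(V)=v_0+\sum_{c\neq c'}b_{c'c}\,\varphi(V_{c'}^*V_c),
\]
where $v_0\in\Q$, and $(b_{c'c})$ is a Hermitian matrix over $\Q+\ii\Q$ with zero diagonal. Both are computable from $M$.

Define a probability distribution on $\cJ$ by $\mu_*=1/2$ and $\mu_c=\bar\pi(x)/(4m)$ for $c=(x,a,1)$ or $(x,a,2)$. In $\Phi$, the term with weight $\pi(x,y)$ involves only $V_*$ and the unitaries attached to $x$ and $y$. The term with weight $\bar\pi(x)$ involves only $V_*$ and those attached to $x$. Therefore there is an integer $K'\geq1$, depending only on $m$ and $\lambda$, such that
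\begin{equation}\label{eq:rows}
\sum_{c'}|b_{c'c}|\leq K'\mu_c\qquad\mbox{for all }c\in\cJ .
\end{equation}

\smallskip

\noindent\emph{Step 2: a bounded observable.} Let $d$ be a common denominator of the $\mu_c$. Split the $d$ levels into classes indexed by $\cJ$, of sizes $n_c=d\mu_c$, and denote by $c(i)$ the class of $i$. Define
\[
W_{ji}=\frac{d\ b_{c(j)c(i)}}{n_{c(i)}\,n_{c(j)}} .
\]
The matrix $W$ is Hermitian with zero diagonal. By (\ref{eq:rows}) we have $\sum_j|W_{ji}|\leq K'$ for every $i$, so $\|W\|\leq K'$. Put $v(\sigma):=v_0+\tr(W\sigma)$.

Let $C$ be the Gram matrix of $d$ unitaries. Choose one of them in each class, uniformly and independently. Then $v(C/d)$ is the expectation of $\Phi$ on the chosen family. Conversely every value of $\Phi$ is obtained by taking equal unitaries within each class. Thus
\begin{equation}\label{eq:value}
\max_{C\in\cF_d}v(C/d)=\sup\Phi .
\end{equation}

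\smallskip

\noindent\emph{Step 3: a finite list of instances.} Let $\theta=\delta/(4K')$. Let $\Lambda_M$ be the set of instances $(d,\sigma)$ such that $d\sigma$ has unit diagonal, its off-diagonal entries lie in $\theta d^{-2}(\Z+\ii\Z)$, and $v(\sigma)\geq1-\delta/2$. This set is finite and computable from $M$.

Suppose that $M$ does not halt, and let $(d,\sigma)\in\Lambda_M$. By (\ref{eq:value}) we have $d\sigma\notin\cF_d$, so the instance is not reachable by Proposition \ref{prop:slice} 1). If ({\bf NR}) holds then, since $W$ has zero diagonal, Proposition \ref{prop:slice} 2) gives $v(\sigma')\leq1-\delta$ for all $\sigma'\in\cC(\rho^{(d)})$. The instance is then $\varepsilon_0$-far, with the universal constant
\[
\varepsilon_0:=\frac{\delta}{2K'} .
\]

Suppose now that $M$ halts. We claim that $\Lambda_M$ contains a reachable instance. First note that $\cF_d$ contains every Hermitian matrix $N$ with unit diagonal and $|N_{ij}|\leq d^{-2}$ for $i\neq j$. Indeed, fix $i\neq j$ and $|z|=1$. Take for the unitaries independent uniform signs, except that $V_i=zV_j$. This shows that $\un+z|e_i\rangle\langle e_j|+\bar z|e_j\rangle\langle e_i|\in\cF_d$. By convexity the same holds for $|z|\leq1$, and $N$ is an average of $d(d-1)/2$ such matrices.

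By (\ref{eq:value}) there is $C\in\cF_d$ with $v(C/d)\geq1$. Rounding the off-diagonal entries of $(1-\theta)C$ to the lattice $\theta d^{-2}(\Z+\ii\Z)$, and putting ones on the diagonal, we obtain a matrix $C'=(1-\theta)C+\theta N$ with $N$ as above. Hence $C'\in\cF_d$. Moreover $|C'_{ij}-C_{ij}|\leq2\theta$, so $v(C'/d)\geq1-2K'\theta=1-\delta/2$. Thus $(d,C'/d)$ belongs to $\Lambda_M$, and it is reachable by Proposition \ref{prop:slice} 1).

\smallskip

\noindent\emph{Step 4: conclusion.} If 1) or 2) were false, there would be a recursively enumerable set of instances which contains $\Lambda_M$ if and only if $M$ does not halt. Since $\Lambda_M$ is finite and computable, the set of machines which do not halt would be recursively enumerable, and this is false.

\medskip

\noindent{\bf Proof of 3).} Let now $\cX$ and $m$ be as in Theorem \ref{theo:fms}, and let $d_0=|\cJ|$. Given a synchronous correlation $p$, consider a vector space with basis $\xi_*,(\xi_{xa})$ and the sesquilinear form defined by
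\[
\langle\xi_*,\xi_*\rangle=1,\qquad\langle\xi_*,\xi_{xa}\rangle=\langle\xi_{xa},\xi_*\rangle=p(a,a|x,x),\qquad\langle\xi_{yb},\xi_{xa}\rangle=p(a,b|x,y).
\]
Let $(\zeta_c)_{c\in\cJ}$ be the vectors $\xi_*$, $\xi_*-2\xi_{xa}$ and $\xi_*+(\ii-1)\xi_{xa}$, and let $C(p)_{cc'}=\langle\zeta_{c'},\zeta_c\rangle$. This matrix is an affine function of $p$ with coefficients in $\Q+\ii\Q$, and it has unit diagonal. We claim that
\begin{equation}\label{eq:equiv}
p\in\cQ(\cX,m)\quad\Longleftrightarrow\quad C(p)\in\cF_{d_0}.
\end{equation}

If $p$ has the form (\ref{def:corr}), then $C(p)$ is the Gram matrix of the unitaries (\ref{eq:honest}). The direct implication follows by continuity. For the converse, recall that $\eta_x^2$ and $\varphi(Z_{yb}^*Z_{xa})$ are linear functions of the Gram matrix. At $C(p)$ the second one equals $p(a,b|x,y)$. The first one equals
\[
\sum_{a,b}p(a,b|x,x)-2\sum_ap(a,a|x,x)+1=0,
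\]
because $p$ is synchronous. If $C(p)$ is a limit of Gram matrices of unitaries, (\ref{eq:round}) therefore shows that $p$ is a limit of arrays (\ref{def:corr}). This proves (\ref{eq:equiv}).

For $d>d_0$ we enlarge $C(p)$ by repeating the vector $\xi_*$, and (\ref{eq:equiv}) remains true with $\cF_d$. Let $p$ have real algebraic entries. One can decide whether $C(p)/d$ is a state. If it is not, then $p\notin\cQ(\cX,m)$. If it is, then by (\ref{eq:equiv}) and Proposition \ref{prop:slice} 1) we have $p\in\cQ(\cX,m)$ if and only if $C(p)/d\in\cC(\rho^{(d)})$. An algorithm for the latter problem would thus contradict Theorem \ref{theo:fms}. \qed

\end{document}
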